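\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\M}{\overline{M}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\Rl}{R^{\mathrm{loop}}}
\newcommand{\Rb}{R^{\partial}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Ar}{\mathcal{A}_r}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fB}{\mathfrak{B}}

\begin{document}

\title{\Large\bf Divisor operators on symmetric products\\
determine Gromov--Witten theory in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

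\begin{abstract}
Let $X$ be a smooth projective variety. We prove that quantum multiplication by
the class of a transposition on the stacks $[\Sym^n(X)]$ determines all
descendant invariants of $X$ in all genera. It also determines the quantum ring
and all genus zero multipoint functions of every symmetric product of $X$. It is
enough to know this operator on two classes, for $n$ in any infinite set. No
semisimplicity or generation hypothesis is needed, and generation by divisors in
fact fails for $X=\bP^2$. The proof rests on a Poincar\'e formula for one-part
Hurwitz cycles.
\end{abstract}

\tableofcontents

\setcounter{section}{-1}
\section{Overview}

\subsection{Results}

A string on a symmetric product of $X$ is a collection of strings on $X$, and the
twist field of a transposition makes them split and join. One may therefore hope
that this single interaction encodes the whole theory. We prove that it does in
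Gromov--Witten theory.

Let $X$ be a connected smooth complex projective variety. The Chen--Ruan
cohomology of $[\Sym^n(X)]$ is spanned by cohomology-weighted partitions
$\mu_1(\gamma_1)\cdots\mu_N(\gamma_N)$ of $n$. Let $(2)$ be the fundamental class
of the sector of transpositions. Following Bryan and Graber \cite{BG}, we use the
extended quantum product $*$, in which a variable $u$ records extra insertions of
$(2)$. When $X$ is a surface, $(2)$ is a divisor class and corresponds to the
boundary divisor of $\Hilb^n(X)$. We call $(2)*-$ the divisor operator in every
dimension.

Cheong \cite{Ch} computed quantum multiplication by divisors for the resolution
$\Ar$ of the type $A_r$ singularity. To pass from there to the ring and to
multipoint functions, he assumed the nonderogatory conjecture of Maulik and
Oblomkov \cite{MO}, which implies that divisors generate. For general $X$ this
route is closed.

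\begin{prop}\label{P2}
If $n\geq 6$ is divisible by $3$, the quantum rings of $[\Sym^n(\bP^2)]$ and of
$\Hilb^n(\bP^2)$ are not generated by divisors, even over the fraction field of
the ring of quantum parameters.
\end{prop}

Our main result is that the divisor operators determine the theory all the same,
provided that $n$ is allowed to vary. They even determine the higher genus theory
of $X$.

\begin{theorem}\label{main}
Let $\omega$ be an ample class on $X$, and let $\cN$ be any infinite set of
integers $n\geq2$. Given the classical cohomology of $X$, each of the following
determines the others:
\begin{enumerate}
\item[(1)] the two products $(2)*n(1)$ and $(2)*n(\omega)$ on $[\Sym^n(X)]$, for
$n\in\cN$;
\item[(2)] the extended quantum products of $[\Sym^n(X)]$, for all $n$;
\item[(3)] the genus zero multipoint functions of $[\Sym^n(X)]$, for all $n$;
\item[(4)] the descendant Gromov--Witten invariants of $X$ in all genera and
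degrees.
\end{enumerate}
\end{theorem}

The reconstruction is finite and universal. Let
$\mu=(\mu_1,\dots,\mu_N)\in\bZ_{>0}^N$ have sum $|\mu|=n$, and let
$(g,N)\neq(0,1)$. The \emph{one-part form}
\begin{equation}\label{P}
P_{g,\mu}(\gamma_0,\dots,\gamma_N)=\sum_\beta Q^\beta\,
\big\langle\, n(\gamma_0),\ \mu_1(\gamma_1)\cdots\mu_N(\gamma_N)\,
\big\rangle_{(2g-1+N,\,\beta)}
\end{equation}
is a series of extended two-point invariants. Up to a scalar it is a coefficient
of $(2)*n(\gamma_0)$; see Section \ref{s:ext}. For $n=1$ we set $P_{g,\mu}=0$. Let
$\Omega_{g,k}$ be the Gromov--Witten classes of $X$.

\begin{theorem}\label{effective}
Let $k\geq1$ and $2g-2+k>0$, and let $\alpha$ be a tautological class on
$\M_{g,k}$. Then the form
$$(\gamma_1,\dots,\gamma_k)\longmapsto
\int_{\M_{g,k}}\alpha\cdot\Omega_{g,k}(\gamma_1,\dots,\gamma_k)$$
is a finite linear combination of contractions of one-part forms $P_{g',\mu}$
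with $|\mu|\leq 3g+k-1$. The coefficients are rational and independent of $X$.
The same holds with the condition $|\mu|\in\cN$ in place of the bound. In both
versions, every factor with $g'\geq1$ has $\gamma_0=1$.
\end{theorem}

Any such bound on $|\mu|$ must grow linearly in $g$; see Section \ref{s:bound}.

The geometry behind these theorems does not involve $X$. Let $Z_g(\mu)$ be the
class in $\M_{g,N+1}$ of the closure of the locus of smooth curves with
$\sum\mu_ix_i\sim|\mu|x_0$.

\begin{theorem}\label{span}
Let $g,k\geq1$. Modulo tautological boundary classes, the tautological Chow ring
of $\M_{g,k}$ is spanned by the classes $\pi_*Z_g(\mu)$ with
$$k\leq N\leq k+g-1,\qquad |\mu|\leq3g+k-1,$$
where $\pi$ forgets $x_0,x_{k+1},\dots,x_N$. The bound on $|\mu|$ may be replaced
by $|\mu|\in\cN$.
\end{theorem}

\subsection{Relation to other work}

The idea of reading higher genus invariants of $X$ from symmetric products is
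Costello's \cite{Co}. His formula uses genus zero multipoint descendant
invariants of $[\Sym^{g+1}(X)]$. Theorem \ref{main} uses one operator of the
small extended ring and no descendants, at the price of larger symmetric powers.
Our Proposition \ref{reduction} is a version of his comparison of virtual
classes.

The closest precedent for Theorem \ref{span} is the work of Ionel \cite{Io}, who
expressed monomials in $\psi$ and $\kappa$ classes through cycles of covers with
two special fibres. For double ramification cycles, the corresponding calculus
was developed by Buryak, Shadrin, Spitz and Zvonkine \cite{BSSZ,BSZ}. It underlies
the quantum Hamiltonians of Buryak and Rossi \cite{BR}, and our induction in
Section \ref{s:taut} follows it.

The orbifold invariants see actual Hurwitz cycles rather than virtual ones. We
show that in the one-part case these cycles are polynomial in $\mu$ modulo
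tautological classes of non-compact type, and that the leading term is given by
Hain's formula \cite{Ha}. This is what lets us use only two classes and an
arbitrary infinite set $\cN$.

On the Crepant Resolution Conjecture, which motivated \cite{Ch}, there has been
much progress: see Pandharipande and Tseng \cite{PT} for $\bC^2$, and Nesterov
\cite{N1,N2} for toric del Pezzo surfaces and for exceptional curve classes on
all projective surfaces. We do not use these results.

\subsection{Outline of the paper}

Section \ref{s:sym} writes genus zero invariants of $[\Sym^n(X)]$ as integrals
over Hurwitz spaces. Section \ref{s:hur} proves a difference equation for one-part
Hurwitz cycles and deduces their polynomiality. Theorem \ref{span} is proved in
Section \ref{s:taut}, and Theorems \ref{main} and \ref{effective} in Section
\ref{s:div}. Section \ref{s:ex} contains Proposition \ref{P2} and discusses the
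limits of the results.

\subsection{Notation and convention}

\begin{enumerate}
\item Chow groups and cohomology have rational coefficients. Odd classes are
allowed, with the usual sign rule.

\item The classes $\Omega_{g,k}(\gamma_1,\dots,\gamma_k)\in H^*(\M_{g,k})[[Q]]$
are summed over effective $\beta\in H_2(X;\bZ)$ with weight $Q^\beta$. They
satisfy the splitting axioms, and an insertion of $1$ is a pullback under the
forgetful map.

\item A \emph{contraction} of multilinear forms on $H^*(X)$ is obtained from their
tensor product by setting some arguments equal to $1$ and inserting the class of
the diagonal into some pairs of arguments.

\item The tautological ring $R^*(\M_{g,k})$ is spanned by the strata of stable
graphs, decorated with $\psi$ and $\kappa$ classes \cite{GP}. We let $\Rb$ be the
span of those whose graph has an edge, and $\Rl\subset\Rb$ the span of those whose
graph contains a cycle. Both are ideals. The system $\Rl$ is preserved by
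forgetful pullback, forgetful pushforward and gluing. The sign $\equiv$ means
equality modulo $\Rl$.

\item We use two theorems of Faber and Pandharipande
\cite[Propositions 1 and 2]{FP}.
\begin{enumerate}
\item[(FP1)] The space of connected admissible covers of genus zero curves with
given ramification profiles pushes forward to a tautological class on the moduli
space of pointed source curves.
\item[(FP2)] For $g\geq1$, every monomial of degree at least $g$ in the $\psi$
classes of $\M_{g,k}$ lies in $\Rb$.
\end{enumerate}
\end{enumerate}

\section{Extended Gromov--Witten theory of symmetric products}\label{s:sym}

\subsection{The extended quantum product}\label{s:ext}

The sector of $[\Sym^n(X)]=[X^n/\mathfrak S_n]$ indexed by a partition $\lambda$
of length $\ell$ has coarse space $X^\ell/\mathrm{Aut}(\lambda)$. We denote by
$\lambda(\vec\gamma)=\lambda_1(\gamma_1)\cdots\lambda_\ell(\gamma_\ell)$ the
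pushforward of $\gamma_1\otimes\cdots\otimes\gamma_\ell$ to this sector. Other
normalizations differ from ours by positive rational factors, which play no role
below.

Let $\langle\ \rangle_\beta$ denote genus zero orbifold invariants \cite{AGV}. The
extended invariants and the extended product are defined by
$$
\langle\alpha_1,\dots,\alpha_m\rangle_{(a,\beta)}
=\frac1{a!}\langle\alpha_1,\dots,\alpha_m,
\underbrace{(2),\dots,(2)}_{a}\rangle_\beta,
$$
$$
(\alpha_1*\alpha_2,\alpha_3)=\sum_{a,\beta}
\langle\alpha_1,\alpha_2,\alpha_3\rangle_{(a,\beta)}\,u^aQ^\beta .
$$
For $a\geq1$, the coefficient of $u^{a-1}Q^\beta$ in $((2)*\alpha_1,\alpha_2)$ is
$a\langle\alpha_1,\alpha_2\rangle_{(a,\beta)}$. Thus the forms \eqref{P} can be
read off from $(2)*n(\gamma_0)$. Multipoint functions are the generating series
with $m\geq3$.

\subsection{Reduction to Hurwitz spaces}

Fix partitions $\lambda^1,\dots,\lambda^m$ of $n$, with $m\geq3$. Consider
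possibly disconnected admissible covers of stable $m$-pointed genus zero curves,
with these profiles and with all preimages of the markings labelled. We use the
smooth stack of twisted covers \cite{ACV}. It is a disjoint union of stacks
$\Hb_\sigma$, where $\sigma$ records how the labelled points are distributed among
the connected components of the cover. There is a source map
$$\phi:\Hb_\sigma\longrightarrow\M_\sigma=\prod_i\M_{g_i,k_i}.$$
Put $\Omega_\sigma=\bigotimes_i\Omega_{g_i,k_i}$.

\begin{prop}\label{reduction}
There is a positive rational number $C$, depending only on the partitions, such
that
$$\sum_\beta Q^\beta\big\langle\lambda^1(\vec\gamma^{\,1}),\dots,
\lambda^m(\vec\gamma^{\,m})\big\rangle_\beta
=C\sum_\sigma\int_{\Hb_\sigma}
\phi^*\Omega_\sigma(\vec\gamma^{\,1},\dots,\vec\gamma^{\,m}).$$
\end{prop}

\begin{proof}
We follow \cite{Co}; compare also \cite{Be}. A map from a twisted curve to
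$[\Sym^n(X)]$ consists of an \'etale cover of degree $n$ and a map $f:C'\to X$
from the coarse curve of the cover. Its relative obstruction theory is given by
$H^*(C',f^*T_X)$. Labelling the preimages of the markings defines a finite \'etale
cover of the space of twisted stable maps of class $\beta$. Let $K$ be the part of
this cover of type $\sigma$. The labelling and the normalization conventions
account for $C$.

A weighting of a prestable curve assigns an effective class to each irreducible
component, with sum $\beta$. Let $\fM$ be the stack of weighted prestable curves
of type $\sigma$ whose components of weight zero are stable. Let $\fH$ be the
stack of twisted covers of type $\sigma$ of prestable genus zero curves, with a
weighting of the cover, such that each unstable component of the base has a
preimage of nonzero weight. Both stacks are smooth, and smooth curves are dense in
them. Contracting unstable components of weight zero gives $\fH\to\fM$. If
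$\M_\sigma(X)$ is the space of stable maps of type $\sigma$ and class $\beta$,
then
$$K=\M_\sigma(X)\times_{\fM}\fH ,$$
and the relative obstruction theory of $K$ is pulled back from $\M_\sigma(X)$.

The map $\fH\to\fM$ is of finite type. It is of Deligne--Mumford type, because an
infinitesimal automorphism of an unstable base component acts nontrivially on a
preimage of nonzero weight. To see that it is proper, it suffices to check the
valuative criterion for families with smooth generic fibre. Suppose given a cover
$C'_\eta\to C_\eta$ over the generic point of a trait, and a model $D$ of
$C'_\eta$ in $\fM$. The components of nonzero weight in the special fibre of $D$
restrict to divisorial valuations on $C_\eta$. After a finite base change there
is a unique minimal semistable pointed model of $C_\eta$ on which they all appear.
By Abhyankar's lemma, its normalization in $C'_\eta$ is an admissible cover after
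a further base change. This cover dominates $D$, since $D$ is the minimal
semistable pointed model containing its components of nonzero weight. We obtain
an extension in $\fH$, and the stability condition forces this choice.

Stabilizing the base gives a map $\fH\to\Hb_\sigma$, hence a proper map
$$\fH\longrightarrow\fB=\fM\times_{\M_\sigma}\Hb_\sigma .$$
The map $\fM\to\M_\sigma$ is flat, and in its fibre over a smooth curve the
singular curves have positive codimension. Therefore $\fB$ is pure-dimensional,
smooth curves are dense in it, and $\fH\to\fB$ is birational.

Costello's pushforward formula, as corrected in \cite{HW}, says that virtual
classes are preserved by pushforward along the base change of a proper birational
map of Deligne--Mumford type. So $[K]^{\mathrm{vir}}$ pushes forward to the virtual
class of $\M_\sigma(X)\times_{\M_\sigma}\Hb_\sigma$ relative to $\fB$. By flatness
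$[\fB]=\phi^![\fM]$, so this class is $\phi^![\M_\sigma(X)]^{\mathrm{vir}}$.
Integrating the evaluation classes gives the formula.
\end{proof}

\begin{lemma}\label{kunneth}
The class $\phi_*[\Hb_\sigma]$ is a sum of exterior products of tautological
classes.
\end{lemma}

\begin{proof}
We induct on $m$. The space $\Hb_\sigma$ is birational to the fibre product over
$\M_{0,m}$ of the Hurwitz spaces of the connected components, each of which is
flat over $\M_{0,m}$. The small diagonal of $\M_{0,m}$ is a linear combination of
exterior products of strata \cite{Ke}. So it suffices to treat the preimage of a
stratum in a connected Hurwitz space. For the open stratum this is (FP1). Over a
boundary stratum the preimage is a linear combination of gluings of Hurwitz spaces
with smaller $m$, and induction applies.
\end{proof}

\section{One-part Hurwitz cycles}\label{s:hur}

\subsection{Definition}

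Let $\mu\in\bZ^N_{>0}$, with $N\geq1$ and $(g,N)\neq(0,1)$. For an integer
$c\leq g$ put
$$d=|\mu|+g-c,\qquad r=3g-1+N-c .$$
Let $H^c_g(\mu)$ be the stack of smooth pointed curves $(C,x_0,\dots,x_N)$ of
genus $g$ with a rational function $f$, taken up to a scalar, such that
\begin{itemize}
\item the only pole of $f$ is $x_0$, and it has order $d$;
\item $f$ vanishes to order $\mu_i$ at $x_i$ and has $g-c$ further simple zeros;
\item $f$ is simply branched over $r$ distinct points of $\bC^*$.
\end{itemize}
Each component has dimension $r-1=\dim\M_{g,N+1}-c$. Let $\Hb^c_g(\mu)$ be its
normalized compactification by admissible covers, with source map $\phi$, and set
$$Z^c_g(\mu)=\phi_*[\Hb^c_g(\mu)]\in R^c(\M_{g,N+1}).$$
This class is tautological by (FP1). It vanishes for $c<0$, and we define it to be
zero for $c>g$. Note that $Z^g_g(\mu)=Z_g(\mu)$.

A cover with a totally ramified fibre is connected. Proposition \ref{reduction}
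and the axiom for insertions of $1$ therefore give
\begin{equation}\label{PZ}
P_{g,\mu}(\gamma_0,\dots,\gamma_N)=C_{g,\mu}\int_{\M_{g,N+1}}
Z_g(\mu)\cdot\Omega_{g,N+1}(\gamma_0,\dots,\gamma_N),
\end{equation}
with $C_{g,\mu}>0$ independent of $X$. Both sides vanish when $|\mu|=1$.

\begin{lemma}\label{dominant}
$Z^0_g(\mu)=1$.
\end{lemma}

\begin{proof}
For $c=0$ the line bundle $\mathcal O(dx_0-\sum\mu_ix_i)$ has degree $g$, so it
has a nonzero section $f$. This function is not constant, since it vanishes at
$x_1$. If $f$ violates one of the three conditions, it has fewer than $r$ branch
points in $\bC^*$. Such functions form families of dimension less than
$r-1=\dim\M_{g,N+1}$. Hence on a general pointed curve all nonzero sections
satisfy the conditions, and there are finitely many up to scalar. A finite
projective space is a point, so $\phi$ is birational.
\end{proof}

\subsection{A difference equation}

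For $I\subset\{1,\dots,N\}$ write $\mu_I=(\mu_i)_{i\in I}$. Let $\iota_{g_1,I}$ be
the map gluing a curve of genus $g_1$, which carries the points of $I$, to a curve
of genus $g_2=g-g_1$, which carries $x_0$ and the remaining points. Let $e_h$ be
the $h$-th unit vector.

\begin{prop}\label{recursion}
For $c\geq0$ and $1\leq h\leq N$,
\begin{multline*}
Z^{c+1}_g(\mu+e_h)-Z^{c+1}_g(\mu)\ \equiv\ (\mu_h\psi_h+d\,\psi_0)\,Z^c_g(\mu)\\
-\sum\rho\cdot(\iota_{g_1,I})_*
\big(Z^{c_1}_{g_1}(\mu_I)\otimes Z^{c_2}_{g_2}(\mu_{I^c},\rho)\big).
\end{multline*}
The sum runs over stable splittings $(g_1,I)$ with $h\in I$, and over $c_1+c_2=c$
with $0\leq c_i\leq g_i$. Here $\rho=|\mu_I|+g_1-c_1$. The node is the pole in the
first factor and the zero of order $\rho$ in the second.
\end{prop}

\begin{proof}
All terms vanish if $c>g$, so assume $c\leq g$. In local coordinates write
$f=Az^{\mu_h}+\cdots$ at $x_h$ and $f=Bz^{-d}+\cdots$ at $x_0$. If $L_i$ denotes
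the cotangent line at $x_i$, then
$$s=A/B$$
is a nowhere vanishing section of $\phi^*(L_h^{\mu_h}\otimes L_0^{d})$ on
$H^c_g(\mu)$. Thus
$$(\mu_h\psi_h+d\,\psi_0)Z^c_g(\mu)=\phi_*\operatorname{div}(s).$$
We compute the right side at the general points of the boundary divisors. There
the base has two components. If $t$ smooths its node, then a node of the cover with
ramification index $\rho$ has a smoothing parameter $\tau$ with $\tau^\rho=t$.

Suppose that $0$ and $\infty$ lie on the same component of the base. Its preimage
is irreducible, contains all the $x_i$, and survives stabilization. So $s$ is a
unit along such a divisor.

Now suppose that $0$ and $\infty$ are separated. The preimage $C_\infty$ of the
component containing $\infty$ is irreducible. A component of the cover over the
other side is called trivial if it has no simple branch point; it is then a cyclic
cover of $\bP^1$. If two components are nontrivial, we can rescale $f$ on one of
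them without changing the source curve, so $\phi$ contracts the divisor. We may
therefore assume that there is exactly one nontrivial component $C_0$. Let $g_1$
be its genus and $I$ its set of markings.

\smallskip
\emph{Case 1: $C_0$ meets $C_\infty$ more than once.}
The dual graph contains a cycle. Up to a unit, $s$ is a monomial in the smoothing
parameters, with exponents determined by the discrete data of the cover. The sum
of the divisors with given discrete data pushes forward to a multiple of the
gluing of the Hurwitz cycles of $C_0$ and $C_\infty$. By (FP1) the contribution
lies in $\Rl$.

\smallskip
\emph{Case 2: they meet once, and $I=\emptyset$.}
If $C_0$ has at least two simple branch points, we can add a constant to
$f|_{C_0}$, so the divisor is contracted. Otherwise $C_0$ is a rational double
cover. Then the stable curve is $C_\infty$, and the limiting function has the same
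orders at $x_0$ and $x_h$ as $f$. So $s$ is a unit.

\smallskip
\emph{Case 3: they meet once, with index $\rho$, and $I\neq\emptyset$.}
Define $c_1$ by $\rho=|\mu_I|+g_1-c_1$, and put $c_2=c-c_1$. Then $C_0$ is a cover
of type $H^{c_1}_{g_1}(\mu_I)$, and $C_\infty$ is one of type
$H^{c_2}_{g_2}(\mu_{I^c},\rho)$. Nearby covers are parametrized by such a pair
together with the smoothing parameter $\tau$ of their common node. So we measure
orders of vanishing in $\tau$. Scale $f$ so that it has a nonconstant limit on
$C_0$. Then $tf$ has a nonconstant limit on $C_\infty$. There are three subcases.

\begin{itemize}
\item Both curves are stable. Then $B\sim t^{-1}$. Also $A\sim1$ if $h\in I$, and
$A\sim t^{-1}$ otherwise. So $s$ has order $\rho$ if $h\in I$, and order $0$
otherwise. These divisors give the sum in the statement.

\item $C_0$ is unstable, so $g_1=0$ and $I=\{i\}$. The cover $C_0$ has
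$\rho-\mu_i-1$ moduli, so the divisor is contracted unless $\rho=\mu_i+1$. In that
case it pushes forward to $Z^{c+1}_g(\mu+e_i)$. In a coordinate at $x_i$ on the
stabilized family, $tf$ is a unit times $z^{\mu_i}(z-\tau)$. So $s$ has order $1$
if $i=h$, and order $0$ otherwise.

\item $C_\infty$ is unstable, so $g_2=0$ and $I=\{1,\dots,N\}$. The cover
$C_\infty$ has $d-\rho-1$ moduli, so we need $\rho=d-1$. The divisor pushes forward
to $Z^{c+1}_g(\mu)$. In a coordinate at $x_0$ on the stabilized family, $f$ is a
unit times $z^{-d}(z-\tau)$. So $B\sim\tau$, and $s$ has order $-1$.
\end{itemize}

Adding these contributions proves the proposition.
\end{proof}

For example, take $g=N=1$ and $c=0$. The sum is empty, $\psi_0=\psi_1$ on
$\M_{1,2}$, and $Z_1(1)=0$. We recover the familiar class
$Z_1(\mu)\equiv(\mu^2-1)\psi_1$ of the locus of nonzero $\mu$-torsion points.

\subsection{A Poincar\'e formula}

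Give the markings of $\M_{g,m}$ weights $\xi_i\in\bQ$ with sum zero. For a
separating boundary divisor $\delta$, let $\xi_\delta$ be the total weight on
either side; it is defined up to sign. Put
$$\theta(\xi)=\frac12\sum_i\xi_i^2\psi_i-\frac12\sum_\delta\xi_\delta^2\,\delta .$$
For integral weights, this is the pullback of the normalized theta divisor under
the Abel--Jacobi map $\mathcal O(\sum\xi_ix_i)$ on curves of compact type
\cite{Ha}. Two properties follow directly from the formula.
\begin{itemize}
\item Adding a marking of weight zero pulls $\theta$ back under the forgetful map.
\item Under a separating gluing map, $\theta$ pulls back to $\theta_1+\theta_2$.
Here each branch of the node gets the weight that makes the sum on its side zero.
\end{itemize}
We abbreviate $\theta(-|\mu|,\mu_1,\dots,\mu_N)$ to $\theta(\mu)$.

\begin{theorem}\label{poincare}
For each $c\geq0$, the function $\mu\mapsto Z^c_g(\mu)$ from $\bZ_{>0}^N$ to
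$R^*(\M_{g,N+1})/\Rl$ is a polynomial of degree at most $2c$. Its homogeneous part
of degree $2c$ is $\theta(\mu)^c/c!$.
\end{theorem}

\begin{proof}
We induct on $c$, for all $g$ and $N$ at once. The case $c=0$ is Lemma
\ref{dominant}. Assume the statement up to $c$.

The right side of Proposition \ref{recursion} is then a polynomial of degree at
most $2c+1$. We may drop the conditions $c_i\leq g_i$ from the sum, since each
added term has a factor which is the zero polynomial. By the gluing property of
$\theta$, the part of degree $2c+1$ is
$$\Big(\mu_h\psi_h+|\mu|\psi_0-\sum_{(g_1,I),\ h\in I}|\mu_I|\,\delta_{g_1,I}\Big)
\frac{\theta(\mu)^c}{c!}
=\frac{\partial}{\partial\mu_h}\,\frac{\theta(\mu)^{c+1}}{(c+1)!},$$
where $\delta_{g_1,I}$ is the image of $\iota_{g_1,I}$.

A function on $\bZ^N_{>0}$ whose first differences are all polynomials of degree
at most $2c+1$ is a polynomial of degree at most $2c+2$. The top parts of the
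differences are the partial derivatives of its top part. This proves the statement
for $c+1$.
\end{proof}

Since $Z_g^{g+1}=0$, we obtain
\begin{equation}\label{vanish}
\theta(\xi)^{g+1}\equiv0\qquad\text{for all }\xi .
\end{equation}
This relation is also a consequence of the double ramification relations of
\cite{CJ}.

\section{Tautological classes}\label{s:taut}

In this section $g\geq1$ and $\Theta(\xi)=\theta(\xi)^g/g!$. Call a class
\emph{divisorial} if it is a polynomial in $\psi$ classes and separating boundary
divisors. Divisorial classes pull back to divisorial classes under forgetful maps.
Under separating gluing maps they pull back to sums of products of divisorial
classes.

\subsection{Removing a cotangent class}

The next lemma is a compact type form of the main identity of \cite{BSSZ}.

\begin{lemma}\label{psi}
If $\xi_i\neq0$, then $\psi_i\Theta(\xi)$ is congruent to a linear combination of
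the classes $\delta\cdot\Theta(\xi)$, with $\delta$ a separating boundary divisor.
\end{lemma}

\begin{proof}
Let $p:\M_{g,m+1}\to\M_{g,m}$ forget the last point. Differentiate \eqref{vanish}
on $\M_{g,m+1}$ at $(\xi,0)$ in the direction $e_i-e_{m+1}$. This gives
$$(\xi_i\psi_i-E)\,p^*\Theta(\xi)\equiv0,$$
where $E$ is a linear combination of separating divisors. Multiply by $\psi_{m+1}$
and push forward. We have $p_*(\psi_i\psi_{m+1})=(2g-2+m)\psi_i$, while
$p_*(E\,\psi_{m+1})$ is again a linear combination of separating divisors.
\end{proof}

\subsection{Proof of Theorem \ref{span}}

For $m\geq k$ let $\pi:\M_{g,m}\to\M_{g,k}$ be the forgetful map. Define
$$U=\Rb+\operatorname{span}\{\pi_*\Theta(\xi)\ :\ k+1\leq m\leq k+g\}
\subset R^*(\M_{g,k}).$$

\smallskip
\emph{Step 1: $\pi_*(\eta\,\Theta(\xi))\in U$ for all $m\geq k$, all $\xi$ and all
divisorial $\eta$.}

We induct on $m$. For $m=k$, the class $\Theta(\xi)$ lies in the ideal $\Rb$ by
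(FP2).

Let $m>k$. The class is polynomial in $\xi$, so we may assume that all $\xi_i$ are
nonzero. If $\eta=1$, then either $m\leq k+g$, or the pushforward vanishes for
dimension reasons. By Lemma \ref{psi}, it remains to treat $\eta=\delta\eta'$,
with $\delta$ a separating divisor and $\eta'$ divisorial.

If both sides of $\delta$ remain stable after forgetting, the pushforward lies in
$\Rb$. Otherwise one side is rational and carries at most one of the $k$ retained
markings. On that side $\theta$ vanishes, by \eqref{vanish} in genus zero. So
$\Theta(\xi)$ restricts to the class $\Theta(\xi')$ of the genus $g$ side.
Integrating over the rational side leaves a class $\pi_*(\eta''\Theta(\xi'))$ with
$\eta''$ divisorial. It comes from a space with $m'$ markings, where $k\leq m'<m$.
Here the node takes the place of the retained marking on the rational side, if
there is one. This class lies in $U$ by induction.

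\smallskip
\emph{Step 2: $U=R^*(\M_{g,k})$.}

Modulo $\Rb$, the ring is spanned by monomials in $\psi$ and $\kappa$ classes. So
it is spanned by pushforwards of monomials $\alpha$ in the $\psi$ classes of the
spaces $\M_{g,m}$, $m\geq k$.

Let $q:\M_{g,m+g}\to\M_{g,m}$ forget $g$ further points. Give these points weight
$1$, give the first marking weight $-g$, and give the others weight $0$. On the
fibre of $q$ over a smooth curve $C$, the class $\theta$ is the pullback of the
principal polarization under the Abel--Jacobi map $C^g\to\mathrm{Jac}(C)$. This
map has degree $g!$, so $q_*\Theta=g!$. Hence
$$g!\,\pi_*\alpha=\pi_*q_*(q^*\alpha\cdot\Theta),$$
which lies in $U$ by Step 1.

\smallskip
\emph{Step 3: interpolation.}

Write $m=N+1$, so that $k\leq N\leq k+g-1$, and call one of the forgotten points
$x_0$. By Theorem \ref{poincare}, the class $\pi_*Z_g(\mu)$ is, modulo $\Rb$, a
polynomial of degree at most $2g$ with top part $\pi_*\Theta(\mu)$.

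Let $S\subset\bZ^N_{>0}$ be any set on which no nonzero polynomial of degree at
most $2g$ vanishes. Then the coefficients of our polynomial are linear combinations
of its values on $S$. One such set is the simplex $\sum(\mu_i-1)\leq2g$, on which
$$|\mu|\leq N+2g\leq3g+k-1.$$
Another is the Zariski dense set $\{\mu:|\mu|\in\cN\}$. Together with Step 2, this
proves the theorem. \qed

\section{Divisor operators}\label{s:div}

\subsection{Proof of Theorem \ref{effective}}

We induct on $3g-3+k$.

A class in $\Rb$ is a sum of gluings of tautological classes on spaces
$\M_{g',k'}$ with $k'\geq1$ and $3g'+k'<3g+k$. By the splitting axioms, its
integral against $\Omega_{g,k}$ is a sum of contractions of integrals on those
spaces. These are covered by induction. So it suffices to treat classes $\alpha$
spanning $R^*(\M_{g,k})/\Rb$.

If $g=0$, this quotient is spanned by $1$. By Lemma \ref{dominant}, we have
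$1=Z_0(\mu)$ for every $\mu$ of length $k-1$. So by \eqref{PZ} the integral is a
multiple of $P_{0,\mu}$. We may take $|\mu|=k-1$, or any larger value in $\cN$.

If $g\geq1$, Theorem \ref{span} lets us take $\alpha=\pi_*Z_g(\mu)$, with $\mu$ in
the required range. The projection formula and \eqref{PZ} give
$$\int_{\M_{g,k}}\pi_*Z_g(\mu)\cdot\Omega_{g,k}(\gamma_1,\dots,\gamma_k)
=C_{g,\mu}^{-1}\,P_{g,\mu}(1,\gamma_1,\dots,\gamma_k,1,\dots,1).$$
All coefficients come from identities on moduli spaces of curves, so they do not
depend on $X$. \qed

\subsection{Proof of Theorem \ref{main}}

We first recall that (4) is equivalent to
\begin{enumerate}
\item[(4$'$)] the integrals $\int\alpha\cdot\Omega_{g,k}$, for all tautological
$\alpha$ and all stable $(g,k)$ with $k\geq1$.
\end{enumerate}
Indeed, by the splitting axioms and the axiom for $1$, the data (4$'$) are
equivalent to the ancestor invariants, in which $\alpha$ is a monomial in $\psi$
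classes. By Kontsevich and Manin \cite{KM}, ancestors and descendants differ by an
invertible operator at each marking, built from genus zero two-point descendants.
These two-point descendants are determined by the genus zero primary invariants,
through the divisor equation and topological recursion. The divisor and dilaton
equations recover the invariants with $k=0$ or with $(g,k)$ unstable.

The implications (3)$\Rightarrow$(2)$\Rightarrow$(1) hold by definition.
Proposition \ref{reduction} and Lemma \ref{kunneth} give (4$'$)$\Rightarrow$(3).

Now assume (1). Then we know $P_{g,\mu}(1,\dots)$ and $P_{g,\mu}(\omega,\dots)$
whenever $|\mu|\in\cN$. For $N\geq3$, Lemma \ref{dominant}, equation \eqref{PZ} and
the divisor equation give
$$P_{0,\mu}(\omega,\gamma_1,\dots,\gamma_N)
=C_{0,\mu}\sum_\beta(\omega\cdot\beta)\,Q^\beta
\langle\gamma_1,\dots,\gamma_N\rangle^X_{0,\beta}.$$
Every length $N$ occurs, since $\cN$ is infinite. As $\omega$ is ample, we obtain
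all genus zero primary invariants with $\beta\neq0$. Those with $\beta=0$ are
classical. Hence we know the forms $P_{0,\mu}$ on all arguments.

In positive genus, Theorem \ref{effective} needs the one-part forms only with
$\gamma_0=1$. It therefore yields (4$'$). \qed

\subsection{The surfaces $\Ar$}

The comparison of virtual classes in Proposition \ref{reduction} is equivariant
for a torus acting on $X$, and the pushforward used there is proper. So the
proposition holds for the equivariant theory of $\Ar$, with integrals defined by
localization. The proof of Theorem \ref{effective} uses only this proposition and
the axioms of $\Omega$, so it holds for $\Ar$ as well.

Consequently, the two-point invariants computed in \cite{Ch} determine the quantum
ring and all multipoint functions of every $[\Sym^n(\Ar)]$, without the
nonderogatory conjecture.

\section{Limits of reconstruction}\label{s:ex}

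\subsection{Proof of Proposition \ref{P2}}

Let $A$ be either quantum ring, over an algebraically closed field $F$ containing
the quantum parameters. It is a commutative Frobenius algebra, and its divisors
span a space of dimension two. The anticanonical degree of every curve is
divisible by $3$, and $u$ has degree zero. So for a primitive cube root of unity
$\zeta$, multiplication by $\zeta^j$ on classes of complex degree $j$ is an algebra
automorphism $\epsilon$ of $A$.

Both rings have the Betti numbers given by G\"ottsche's formula \cite{Go}. Hence
$$\sum_n\operatorname{tr}(\epsilon\,|\,A)\,z^n
=\prod_{m\geq1}\frac1{(1-\zeta^{m-1}z^m)(1-\zeta^mz^m)(1-\zeta^{m+1}z^m)}
=\prod_{m\geq1}\frac1{1-z^{3m}} .$$
For our $n$, the trace is the number of partitions of $n/3$, which is at least $2$.

Suppose that divisors generate $A$. Then $\operatorname{Spec}A$ is a subscheme of
the affine plane, invariant under scaling by $\zeta$. Its points other than the
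origin are permuted freely, so they contribute nothing to the trace.

The local factor $A_0$ at the origin is therefore nonzero. It is Gorenstein of
codimension two, hence a complete intersection $F[[x,y]]/(f_1,f_2)$. We may choose
$f_1,f_2$ to be eigenvectors of $\epsilon$, with eigenvalues $\zeta^a,\zeta^b$.
Compute the alternating trace of $\epsilon$ on $\operatorname{Tor}_*(A_0,F)$ from
each of the two Koszul resolutions. This gives
$$(1-\zeta)^2\operatorname{tr}(\epsilon\,|\,A_0)=(1-\zeta^a)(1-\zeta^b).$$
So the trace has absolute value at most $1$, a contradiction. \qed

\subsection{The size of $n$}\label{s:bound}

Let $X$ be a general curve of genus $g\geq2$. Its gonality is
$\lfloor(g+3)/2\rfloor$. For smaller $n$, the variety $\Sym^n(X)$ contains no
rational curve, so the one-part forms with $|\mu|=n$ do not depend on $Q$. On the
other hand, the identity map of $X$ contributes the term $Q^{[X]}$ to
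$\int\Omega_{g,1}(\mathrm{pt})$. So the bound $3g+k-1$ in Theorem \ref{effective}
cannot be replaced by any number below $\lfloor(g+3)/2\rfloor$.

\subsection{Closing remarks}

Theorem \ref{main} recovers the ring of one symmetric product from the operators
on infinitely many others. It does not prove the nonderogatory conjecture for
$\Ar$, and it makes no assertion about Hilbert schemes.

On the side of the symmetric products it concerns genus zero. Covers of curves of
positive genus can give non-tautological classes \cite{GP}, so Lemma \ref{kunneth}
does not extend to higher genus.

The formulas of Theorem \ref{effective} are not linear in the divisor operator.
We do not know whether the cycles of connected covers with at most three
non-simple fibres, which underlie the structure constants of the quantum product,
already span the tautological rings.

\end{document}
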